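\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{te}{Theorem}[section]
\newtheorem{lemma}[te]{Lemma}
\newtheorem{cor}[te]{Corollary}
\newtheorem*{mte}{Main Theorem}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\newtheorem*{open}{Open problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hh}{\mathbf{h}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Almost commuting tuples need not be near commuting tuples]{Almost commuting tuples of matrices need not be near commuting tuples in the Hilbert--Schmidt norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

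\begin{abstract}
We show that, for every sufficiently large $k$, there are $k$-tuples of contractions which almost commute in the normalized Hilbert--Schmidt norm and stay at a definite distance from all commuting $k$-tuples of matrices. Thus Rosenthal's problem has a negative answer for tuples. No condition on adjoints or on norms is imposed on the commuting matrices.
\end{abstract}

\maketitle

\section{Introduction}

In 1969 Rosenthal \cite{Ro} asked whether matrices which almost commute in the Hilbert--Schmidt norm are close to matrices which commute. In its dimension-free form, the question concerns contractions $A\in M_N(\C)$ and the norm $\|A\|_2=(\frac1N\Tr A^*A)^{1/2}$, and the estimates must not depend on $N$. It has been studied both for pairs and for $k$-tuples.

For the operator norm, the corresponding question has a positive answer for self-adjoint pairs \cite{Lin}. It has a negative answer for self-adjoint triples \cite{Da}, unitary pairs \cite{Vo} and general pairs \cite{Cho}. The topological obstructions behind these counterexamples are invisible to $\|\cdot\|_2$. For this norm the answer is positive for any number of self-adjoint, unitary or normal matrices; see \cite{HL,Gl,FK,HS}, and \cite{BK} for recent estimates. These results rest on the spectral theorem, and they leave open the case of general matrices, which is listed in \cite[Problem 1]{Gl} and discussed in \cite{Io}. We prove that the theorems on $k$-tuples do not extend to that case.

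\begin{mte}
There exist $k_0\in\mathbb N$ and $\varepsilon>0$ with the following property. For every $k\geqslant k_0$ and $\delta>0$ there are $N$ and contractions $A_1,\dots,A_k\in M_N(\C)$ such that
\[\|A_iA_j-A_jA_i\|_2<\delta\quad\text{for all }i,j,\]
while $\max_i\|A_i-B_i\|_2\geqslant\varepsilon$ for all pairwise commuting $B_1,\dots,B_k\in M_N(\C)$.
\end{mte}

The closest earlier result is due to Ioana \cite{Io}. He found contractions $A,B$ such that $A$ almost commutes with $B$ and $B^*$, but no nearby $A',B'$ satisfy both relations exactly. The adjoint is essential in his argument, which deals with commuting von Neumann algebras. In our situation the matrices $B_i$ generate an arbitrary commutative algebra.

The proof has two independent parts. The first shows that commutation, in an unrestricted number of variables, controls arbitrary group relations up to errors of small rank. Lifts are defined in Section~\ref{sec:ultra}.

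\begin{te}[Theorem~\ref{thm:rank}]\label{thm:intro}
Suppose that every commuting finite tuple in a tracial ultraproduct of matrix algebras lifts to commuting matrices. Then every unitary solution of a finite system of equations $ab=c$ in such an ultraproduct lifts to matrices which satisfy the equations up to errors of vanishing normalized rank.
\end{te}

To prove this, we enlarge a commuting tuple by many random operators of square zero. A parameter count forces any commuting lift of the larger tuple to satisfy additional polynomial relations. Counts of this kind are the classical way to show that varieties of commuting tuples are reducible \cite{Ge,Gu}, and the conclusion is in the spirit of Jelisiejew's universality theorem for Hilbert schemes of points \cite{Je}. Group relations are then encoded by Dowling geometries \cite{Do}, as K\"uhne and Yashfe do in the rank metric \cite{KY}.

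The second part, Theorem~\ref{thm:rigid}, exhibits a solution which has no such lift. It comes from irreducible representations of a Kazhdan group in which a fixed element acts by a scalar close to $1$. Such scalars were used to obtain instability by Ioana, Spaas and Wiersma \cite{ISW}. We must also exclude matrices which are not unitary and which violate the relations in small rank. For this we use Garland's method \cite{Ga,DJ,EJ}, in a nonlinear form similar to \cite{Wa,IN}. The closest work here is the recent preprint \cite{NLS}, which gives a spectral criterion for unitarizing rank-approximate representations; we do not use its results.

The number $k_0$ given by the proof is very large and we do not estimate it. In particular, our argument says nothing about pairs.

\begin{open}
Does the Main Theorem hold with $k_0=3$?
\end{open}

\section{Matrices and ultraproducts}\label{sec:ultra}

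\subsection{The tracial ultraproduct}
Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. A \emph{scale} is a sequence of positive integers $u=(u_\nu)$ tending to infinity. We usually omit the index $\nu$. Statements about sequences are meant for $\omega$-almost all $\nu$. Limits and the symbols $o(\cdot)$, $O(\cdot)$ are taken along $\omega$. We write $\Tr$ for the unnormalized trace and put $\tr=\frac1u\Tr$.

A \emph{space} $V$ is a sequence of finite-dimensional Hilbert spaces with $\dim V=O(u)$. We put $|V|=\lim\dim V/u$. Let $\M(V)$ be the quotient of the algebra of norm-bounded sequences $X\in\End(V)$ by the ideal of those with $\tr X^*X=o(1)$. This is a finite von Neumann algebra with faithful trace $\lim\tr$. We write $|p|$ for the trace of a projection $p$. Recall that $|p\wedge q|\geqslant|p|+|q|-|e|$ for projections $p,q\leqslant e$. An operator between two spaces is regarded as an operator on their direct sum.

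\subsection{Lifts}

\begin{de}
A sequence $X\in\End(V)$ is \emph{tame} if it is the sum of a bounded sequence and a sequence of rank $o(u)$. Its \emph{class} $[X]\in\M(V)$ is the image of the bounded summand, and $X$ is a \emph{lift} of $[X]$. The class $[P]$ of a subspace $P\subseteq V$ is that of the orthogonal projection onto it. We write $X\equiv Y$ if $\rk(X-Y)=o(u)$.
\end{de}

The map $X\mapsto[X]$ is a well-defined $*$-homomorphism on tame sequences.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(i)]
\item A sequence $X$ lifts $0$ if and only if it is the sum of a sequence of norm $o(1)$ and a sequence of rank $o(u)$. This holds whenever $\tr(X^*X)^{s/2}=o(1)$ for some $s>0$.
\item If $X$ is tame and $XP\subseteq Q$, then the range projection of $[X][P]$ is at most $[Q]$. In particular, $XP=0$ implies $[X][P]=0$.
\item Every projection $q\leqslant[P]$ lifts to a subspace of $P$.
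\item If $\dim P=\dim Q$ and $r\leqslant[P]\wedge[Q]$, then there is a unitary $X\colon P\to Q$ with $[X]r=r$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), cut the singular values at a threshold tending slowly to $0$. For (ii), take classes in $(1-Q)XP=0$. For (iii), compress a bounded self-adjoint lift of $q$ to $P$ and take its spectral subspace for $[\frac12,\infty)$. For (iv), lift $r$ to $P_1\subseteq P$ and $Q_1\subseteq Q$. The polar part of $Q_1P_1$, restricted to the singular values at least $\frac12$, is a partial isometry of class $r$. Extend it to a unitary.
\end{proof}

We often apply (ii) in the following way. Let $X$ be a lift of a tuple $x$, and let $f$ be a sequence of non-zero polynomials in a fixed finite-dimensional space, with $f(X)P=0$. After rescaling $f$ to norm one, it has a non-zero limit $f_\omega$, and $f_\omega(x)[P]=0$. We call $f_\omega$ the \emph{normalized limit} of $f$.

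\section{Stability}

We restate stability as a lifting property, as in \cite[Theorem 4.2]{AP} and \cite{HS}.

\begin{de}
\emph{Property} (L) is the following assertion: for every scale, every space $V$ and every $k$, each commuting $k$-tuple in $\M(V)$ has a lift consisting of commuting $k$-tuples.
\end{de}

\begin{lemma}\label{lem:L}
If \textup{(L)} fails, then the Main Theorem holds. It then also holds with $\|\cdot\|_2$ replaced by the normalized Schatten $s$-norm, for any fixed $1\leqslant s<\infty$.
\end{lemma}

\begin{proof}
Let $x$ be a commuting $k_0$-tuple in $\M(V)$ with no commuting lift. Then $|V|>0$. After rescaling $x$, we lift it to a tuple $A$ of contractions. Its commutators tend to $0$ in the norm under consideration. If the distance from $A$ to the commuting tuples tended to $0$, Lemma~\ref{lem:basic}(i) would give a commuting lift of $x$. So this distance is at least some $\varepsilon>0$. For $k>k_0$, append zero matrices.
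\end{proof}

In the next three sections we derive consequences of (L).

\section{Counting homomorphisms}

A commuting $m$-tuple on $V$ is the same as a structure of module over the polynomial ring in $m$ variables. We need a lower and an upper bound for the dimension of a space of module homomorphisms.

\subsection{Random operators}
We use two classical facts on complex affine varieties.

\begin{enumerate}[(A)]
\item The degrees of the irreducible components of a subset of $\C^n$ defined by equations of degree at most $2$ have sum at most $2^n$. Passing from an irreducible variety to the closure of a linear image increases neither dimension nor degree. See \cite{He}.
\item Let $Z\subseteq\C^n$ be irreducible, of dimension $s$ and degree $d$. The $2s$-dimensional volume of the part of $Z$ in a ball of radius $r$ is at most $d\pi^sr^{2s}/s!$. It is at least $\pi^sr^{2s}/s!$ if the centre lies on $Z$. These are the Crofton bound and Lelong's inequality; see \cite{Chi}.
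\end{enumerate}

\begin{lemma}\label{lem:random}
Let $T,E\subseteq V$ be subspaces with $|T|,|E|>0$, let $m\in\mathbb N$ and let $\gamma>0$. There exist $k$ and bounded sequences $Y_1,\dots,Y_k\colon T\to E$ with the following property. Give $V$ any structure of module over the polynomial ring $R$ in $m$ variables, and let $M\supseteq T$ be a submodule. If there are $Y_j'\in\Hom_R(M,V)$ such that $Y'_j|_T$ lifts $[Y_j]$ for all $j$, then
\[\dim\Hom_R(M,V)\geqslant(|T||E|-\gamma)u^2.\]
\end{lemma}

\begin{proof}
Put $N=\dim V$, $D=\dim T\dim E$ and $D'=(|T||E|-\gamma)u^2$. We choose first a large $k$ and then a small $\varepsilon\in(0,1)$, both independent of $\nu$.

For each integer between $\dim T$ and $N$, fix a vector space $M'\supseteq T$ of that dimension. Consider the algebraic set of all tuples
\begin{gather*}
A_i\in\End(M'),\quad B_i\in\End(V)\qquad(i\leqslant m),\\
Y'_j\colon M'\to V,\quad G_j\colon T\to\C^{\lfloor\varepsilon u\rfloor},\quad F_j\colon\C^{\lfloor\varepsilon u\rfloor}\to E,\quad L_j\colon T\to E\qquad(j\leqslant k)
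\end{gather*}
satisfying $Y'_jA_i=B_iY'_j$ and $L_j=F_jG_j$. It is defined by quadrics in at most $Ku^2$ variables, where $K$ does not depend on $\varepsilon$. Call an irreducible component \emph{thin} if, at one of its points, the space of intertwiners from $(A_i)$ to $(B_i)$ has dimension less than $D'$. This condition is Zariski open. Hence a thin component has dimension at most
\[2mN^2+k(D'+2\varepsilon uN)\leqslant kD-\tfrac12k\gamma u^2,\]
provided $k$ is large and $\varepsilon$ is small. Map the thin components to $\Hom_\C(T,E)^k=\C^{kD}$ by the linear map $(P_EY'_j|_T-L_j)_j$, where $P_E$ is the orthogonal projection. Let $\mathcal Z$ be the union of the closures of the images, over all $M'$. By (A), their degrees have sum at most $N2^{Ku^2}$.

Give $\C^{kD}$ the unnormalized Hilbert--Schmidt norm and put $r=\sqrt u$. Let $Z$ be one of these closures, of dimension $s$ and degree $d$. By (B), an $\varepsilon r$-separated subset of $Z\cap B(0,2r)$ has at most $d(5/\varepsilon)^{2s}$ points. So the points of $B(0,r)$ within $\varepsilon r$ of $Z$ are covered by that many balls of radius $2\varepsilon r$. The proportion of $B(0,r)$ lying within $\varepsilon r$ of $\mathcal Z$ is therefore at most
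\[N\,2^{Ku^2}\,10^{2kD}\,\varepsilon^{k\gamma u^2}.\]
This tends to $0$ if $\varepsilon$ is small. Moreover, a uniformly random point of $B(0,r)$ has operator norms $O(1)$ with probability tending to $1$. Indeed, a standard Gaussian point has operator norms $O(\sqrt u)$ and Hilbert--Schmidt norm of order $u$. We can thus choose a bounded $(Y_j)$ at distance at least $\varepsilon r$ from $\mathcal Z$.

Now let $M$ and $Y'_j$ be as in the statement. By Lemma~\ref{lem:basic}(i), there are $L_j$ of rank $o(u)$ with $\|P_EY'_j|_T-L_j-Y_j\|=o(1)$. If $\dim\Hom_R(M,V)<D'$, we obtain a point of $\mathcal Z$ at distance $o(r)$ from $(Y_j)$, a contradiction.
\end{proof}

\subsection{Cyclic filtrations}
For a module $V$ and an ideal $J$, let $V[J]=\{v\in V:Jv=0\}$. For an element $f$, let $V[f]$ be its kernel. The next lemma concerns a single module rather than a sequence. The end of its proof is Amitsur's argument on locally linearly dependent operators; see \cite{BS}.

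\begin{lemma}\label{lem:filtration}
Let $R$ be a commutative unital $\C$-algebra, $V$ a finite-dimensional module, $T\subseteq V$ a subspace and $C\geqslant1$. Let $\mathcal F\subseteq R$ be a subspace of dimension greater than $C$. Then there are a non-zero $f\in\mathcal F$ and a family of at most $\dim T$ ideals $J_j$, each of codimension at most $C$, such that
\[\dim\Hom_R(RT,V)\leqslant\frac{(\dim V)^2}{C}+\sum_j\dim V[J_j],\qquad\sum_j\codim J_j\leqslant C+\dim V[f].\]
\end{lemma}

\begin{proof}
Choose $t_1,\dots,t_g\in T$ successively, for as long as possible, so that each increases the dimension of the generated submodule by more than $C$. Then $g\leqslant\dim V/C$. Put $M=RT$ and $Q=M/(Rt_1+\dots+Rt_g)$. Every element of the image $\bar T$ of $T$ in $Q$ generates a submodule of dimension at most $C$.

Complete $t_1,\dots,t_g$ to a basis of $T$. For $j>g$, let $J_j$ be the annihilator of $t_j$ modulo $Rt_1+\dots+Rt_{j-1}$. Then $\codim J_j\leqslant C$ and $\sum_j\codim J_j=\dim Q$. A homomorphism vanishing on $t_1,\dots,t_{j-1}$ sends $t_j$ into $V[J_j]$. This gives the first inequality.

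Choose $t\in\bar T$ with $\dim\mathcal Ft$ maximal. Since $\dim\mathcal Ft\leqslant C$, some non-zero $f\in\mathcal F$ kills $t$. If $ft'\notin\mathcal Ft$ for some $t'\in\bar T$, then $\mathcal F(t+st')$ has larger dimension for small $s\ne0$. Hence $f\bar T\subseteq\mathcal Ft$, and so $fQ\subseteq Rt$. It follows that
\[\dim Q\leqslant C+\dim M/fM=C+\dim M[f]\leqslant C+\dim V[f].\qedhere\]
\end{proof}

\section{Lifts with prescribed annihilators}

For a commuting tuple $x$ and a projection $p$, let $\Ann_x(p)$ be the ideal of polynomials $g$ with $g(x)p=0$. It has finite codimension if the entries of $x$ are nilpotent. We use the same notation for commuting matrices and subspaces.

\begin{te}\label{thm:ann}
Assume \textup{(L)}. Let $x$ be a commuting finite tuple of nilpotent elements of $\M(U)$, and let $(p_i)$ be a finite family of projections in $\M(U)$. Then there are a commuting lift $X$ of $x$ and subspaces $P_i$ lifting $p_i$ such that
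\[\codim\Ann_X(P_i)\leqslant\codim\Ann_x(p_i)\quad\text{for all }i.\]
\end{te}

\begin{proof}
We use induction on the number of projections, for all scales, spaces and tuples at once. With no projections, the statement is (L). Suppose that it holds for families of the size of $(p_i)$, and add a projection $p\neq0$. Change the scale so that $\dim U=u$.

Let $R$ be the polynomial ring acting through $x$. Put
\[I=\Ann_x(p),\quad A=R/I,\quad A_0=R/\Ann_x(1),\quad\ell=\dim A,\quad\ell_i=\codim\Ann_x(p_i).\]
Fix a linear complement $B$ of $I$ in $R$ and inner products on $A$ and $A_0$. By Lemma~\ref{lem:basic}(iii), we may enlarge $p$ and assume that it is the common kernel of the $g(x)$, $g\in I$.

Fix $\beta\in(0,1)$. Choose $n>\max(3\ell+3,8/\beta)$, and put $n_0=\beta/\dim A_0$ and $\gamma=\beta n_0/4$. Choose an integer $C>(2n\ell+2)^2/\gamma$, and put $c=C+\ell+\sum_i\ell_i$.

\medskip
\emph{Step 1: a larger tuple.} Take spaces $H,H_0$ with $|H|=n$ and $|H_0|=n_0$. Let $V_+$ and $V_-$ be two copies of $A\otimes H$, and put
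\[V_0=A_0\otimes H_0,\qquad W=V_0\oplus V_-\oplus U,\qquad V=V_+\oplus W,\qquad v=|W|=n\ell+1+\beta.\]
Extend $x$ to $V$ by multiplication on $A$ and on $A_0$.

Let $\sigma$ be the cyclic shift of an orthonormal basis of $H$. For $1\leqslant j\leqslant c$, let $w_j$ be the class of the operator which is $1\otimes\sigma^j\colon V_+\to V_-$ and vanishes on $W$. Let $R'\supseteq R$ be the polynomial ring acting through $(x,w)$, and let $\mathcal F\subseteq R'$ be spanned by $1$ and the $c$ new variables. The spectral measure of $[\sigma]$ has no atoms, so a non-zero polynomial in $[\sigma]$ has zero kernel. Also $w_iw_j=0$. Hence
\begin{equation}\label{eq:ker}
\ker f(w)\leqslant[W]\quad\text{for all non-zero }f\in\mathcal F.
\end{equation}

Let $P\subseteq U$ be any lift of $p$. Apply Lemma~\ref{lem:random}, for the ring $R'$ and the number $\gamma$, to each of the pairs
\[T=1\otimes H\subseteq V_+,\quad E=V_-\oplus P\qquad\text{and}\qquad T_0=1\otimes H_0\subseteq V_0,\quad E_0=V_-\oplus U.\]
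Since $I$ kills $[E]$, the class of each operator $Y\colon T\to E$ so obtained extends to an element $y\in\M(V)$ commuting with $x$. Namely, $y(g\otimes\xi)=g(x)[Y](1\otimes\xi)$ on $V_+$, for $g\in B$, and $y=0$ on the other summands. In the same way, the operators $T_0\to E_0$ extend to elements supported on $V_0$. Let $y$ now denote the tuple of all these extensions.

The entries of $w$ and $y$ map into $V_-\oplus U$ and vanish there. So $(x,w,y)$ is a commuting tuple of nilpotent elements, and the annihilator of $p_i$ for this tuple still has codimension $\ell_i$. The induction hypothesis gives a commuting lift of $(x,w,y)$, and lifts $P_i\subseteq V$ of $p_i$ whose annihilators have codimension at most $\ell_i$. From now on $V$ is an $R'$-module through this lift. The lifted entries of $y$ are module endomorphisms.

\medskip
\emph{Step 2: upper bounds.} Let $J$ be any sequence of ideals of $R'$ with $\codim J\leqslant c$, and let $q=[V[J]]$. Then:
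\begin{enumerate}[(a)]
\item $q\leqslant[W]$, and so $|q|\leqslant v$;
\item if $g(x)q=0$ for some $g\in R\setminus I$, then $|q|\leqslant v-n$;
\item if $\codim J<\ell$, then $|q|\leqslant v-n$.
\end{enumerate}
For (a), apply \eqref{eq:ker} to the normalized limit of a non-zero element of $J\cap\mathcal F$. For (b), note that $g$ acts non-trivially on $A$, so the range of $g(x)$ on $V_-$ has trace at least $n$. For (c), apply (b) to the normalized limit of a non-zero element of $J\cap B$. Since the sequence $J$ is arbitrary, the resulting bounds on $\dim V[J]$ hold up to $o(u)$ uniformly in $J$.

\medskip
\emph{Step 3: two ideals.} Apply Lemmas~\ref{lem:random} and~\ref{lem:filtration} to $R'T_0$. We get at most $\dim T_0$ ideals of codimension at most $C$, whose annihilated subspaces have total dimension at least $(n_0|E_0|-2\gamma)u^2$. One of them, $J_0$, therefore satisfies
\begin{equation}\label{eq:J0}
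|V[J_0]|\geqslant|E_0|-2\gamma/n_0\geqslant v-2\beta.
\end{equation}

Put $e=|E|=n\ell+|p|$, so that $v\leqslant e+2$. The same lemmas, applied to $R'T$ and combined with \eqref{eq:ker}, give at most $\dim T$ ideals $J_j$ of codimension at most $C$ with
\begin{equation}\label{eq:count}
\sum_j\dim V[J_j]\geqslant(ne-2\gamma)u^2,\qquad\sum_j\codim J_j\leqslant(v+o(1))u.
\end{equation}
We claim that one of these ideals, $J$, has codimension $\ell$ and satisfies $\dim V[J]>(e-\beta)u$. Suppose not. Then, for all $j$,
\[\dim V[J_j]\leqslant\big(e-\beta-3\ell+3\codim J_j\big)u.\]
For codimension greater than $\ell$, this follows from (a), since $v<e-\beta+3$. For codimension less than $\ell$, it follows from (c), since $v-n<e-\beta-3\ell$. Sum over $j$, using \eqref{eq:count} and $e-\beta-3\ell\geqslant0$. We obtain
\[ne-2\gamma\leqslant n(e-\beta-3\ell)+3v\leqslant ne-n\beta+6.\]
This contradicts $n\beta>8$ and proves the claim.

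Put $q=[V[J]]$, so that $|q|\geqslant e-\beta>v-n$. Let $g\in I$ be non-zero. The ideal $J$ meets $\C g\oplus B$ non-trivially, so $q$ is killed by a normalized limit $\alpha g+b$ with $\alpha\in\C$ and $b\in B$. By (b), $b=0$. Hence $g(x)q=0$ for every $g\in I$. Together with (a) and the maximality of $p$, this gives
\begin{equation}\label{eq:q}
q\leqslant[V_0]+[V_-]+p,\quad\text{and the difference has trace at most }2\beta.
\end{equation}

\medskip
\emph{Step 4: removing the auxiliary summands.} Intersect $J_0$, $J$ and the annihilators in $R'$ of the $P_i$. The resulting ideal has codimension at most $c$. Let $V'$ be the submodule which it annihilates. Then $V'$ contains $V[J_0]$, $V[J]$ and all the $P_i$. By (a) and \eqref{eq:J0}, we have $[V']\leqslant[W]$ and $|V'|\geqslant v-2\beta$.

Let $T_-=1\otimes H\subseteq V_-$. Lift $[T_-]\wedge q$ to a subspace $L\subseteq V[J]$, and lift $p\wedge q$ to a subspace $P'\subseteq V[J]$. By \eqref{eq:q}, $|L|\geqslant n-2\beta$ and $|P'|\geqslant|p|-2\beta$. The submodule $F=R'L$ has dimension at most $\ell\dim L$, because $\codim J=\ell$. Its class dominates the ranges of $g(x)[L]$, $g\in B$. The join of these ranges lies under $[V_-]$ and has trace $\ell|L|$, so it equals $[F]$. Thus $[F]\leqslant[V_-]$ and $|F|\geqslant\ell(n-2\beta)$.

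Identify the $R$-module $V'/F$ with $U'=V'\ominus F$, on which the variables act by compression. The projection $r=[V']\wedge[U]$ is orthogonal to $[F]$. Therefore
\[r\leqslant[U']\wedge[U],\qquad|r|\geqslant1-2\beta,\qquad|U'|\leqslant1+\beta+2\ell\beta.\]
The classes of the $P_i$ and of $P'$ lie under $r$. Hence their images in $U'$ have the same classes. The annihilators of these images in $R$ have codimension at most $\ell_i$ and $\ell$, respectively.

If $\dim U'<u$, add an orthogonal summand inside $V$, and let the variables act on it by zero. If $\dim U'>u$, replace $U'$ by a submodule of dimension $u$, which exists by simultaneous triangularization. In the latter case, intersect the distinguished subspaces with this submodule, and $r$ with its class. This loses trace $O(\beta)$, with a constant depending only on $\ell$. Now transport everything to $U$ by Lemma~\ref{lem:basic}(iv).

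We obtain a tame commuting tuple $X^\beta$ on $U$ with $r[X^\beta]r=rxr$ and $|r|\geqslant1-O(\beta)$. In particular, the entries of $[X^\beta]-x$ have range projections of trace $O(\beta)$. We also obtain subspaces with the required annihilators, whose classes lie under the $p_i$ and $p$ and differ from them by trace $O(\beta)$.

\medskip
\emph{Step 5: the limit $\beta\to0$.} Fix bounded lifts of $x$, of the $p_i$ and of $p$. For $j\geqslant2$, apply the construction with $\beta=1/j$. On a set $\Omega_j\in\omega$, the matrices and projections obtained satisfy the required algebraic conditions, and differ from the fixed lifts by a term of norm at most $1/j$ plus a term of rank $O(1/j)u$. For each $\nu$, use the data for the largest $j\leqslant\nu$ with $\nu\in\Omega_j$. This $j$ tends to infinity along $\omega$. By Lemma~\ref{lem:basic}(i), we get the desired lifts.
\end{proof}

\section{Relations modulo small rank}

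\begin{te}\label{thm:rank}
Assume \textup{(L)}. Let $\Sigma$ be a finite set and $\mathcal R\subseteq\Sigma^3$. Let $\pi(a)\in\M(H)$, $a\in\Sigma$, be unitaries with $\pi(a)\pi(b)=\pi(c)$ for all $(a,b,c)\in\mathcal R$. Then there are lifts $Z_a$ of $\pi(a)$ with $Z_aZ_b\equiv Z_c$ for all $(a,b,c)\in\mathcal R$.
\end{te}

\begin{proof}
We may assume that $\dim H=u$. Enlarging $\Sigma$ and $\mathcal R$, we may also assume that $\Sigma$ has an element $1$ with $\pi(1)=1$, and that $\mathcal R$ contains all triples $(a,1,a)$ and $(1,a,a)$.

Let $e_1,e_2,e_3\colon H\to H^3$ be the coordinate embeddings. Our \emph{points} are the symbols $o_1,o_2,o_3$ and $a_{ij}$, where $a\in\Sigma$ and $1\leqslant i<j\leqslant3$. Attach to them the operators
\[\iota_{o_i}=e_i,\qquad\iota_{a_{ij}}=e_i-e_j\pi(a).\]
Our \emph{lines} are the triples $(o_i,o_j,a_{ij})$, and the triples $(b_{12},a_{23},c_{13})$ with $(a,b,c)\in\mathcal R$. For each line $\lambda=(\alpha,\beta,\gamma)$ there is a unitary $t_\lambda$ with $\iota_\gamma=\iota_\alpha+\iota_\beta t_\lambda$. It is $-\pi(a)$ in the first case and $\pi(b)$ in the second.

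Let $m$ be the number of points. Put $U=H^3\oplus\bigoplus_\alpha H_\alpha$, with one copy $H_\alpha$ of $H$ for each point. Let $x_\alpha\in\M(U)$ be $\iota_\alpha\colon H_\alpha\to H^3$, extended by zero. All products $x_\alpha x_\beta$ vanish. We consider two kinds of projections.
\begin{itemize}
\item For a point $\alpha$, let $p_\alpha=1-[H_\alpha]$. An affine form kills $p_\alpha$ if and only if it is a multiple of $x_\alpha$. So $\codim\Ann_x(p_\alpha)=m$.
\item For a line $\lambda=(\alpha,\beta,\gamma)$, let $p_\lambda$ be the sum of $[H^3]$ and the range projection of $(1,t_\lambda,-1)\colon H\to H_\alpha\oplus H_\beta\oplus H_\gamma$. Then $|p_\lambda|=4$. An affine form kills $p_\lambda$ if and only if it has no constant term and its coefficients at $\alpha,\beta,\gamma$ are equal. So $\codim\Ann_x(p_\lambda)=3$.
\end{itemize}
Let $X$, $P_\alpha$, $P_\lambda$ be given by Theorem~\ref{thm:ann}.

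The affine forms make up a space of dimension $m+1$, so a non-zero one, $f_\alpha$, kills $P_\alpha$. Its normalized limit is a multiple of $x_\alpha$. After rescaling, $X'_\alpha=f_\alpha(X)$ is a lift of $x_\alpha$. Its range $B_\alpha$ has dimension at most $\codim P_\alpha=u+o(u)$.

For a line $\lambda=(\alpha,\beta,\gamma)$, some non-trivial combination $c_0+c_\alpha X'_\alpha+c_\beta X'_\beta+c_\gamma X'_\gamma$ kills $P_\lambda$. As $|P_\lambda|=4$, the three operators have a common non-zero null vector in $P_\lambda$. Hence $c_0=0$. The normalized limit of $(c_\alpha,c_\beta,c_\gamma)$ is a multiple of $(1,1,1)$, so $c_\gamma\neq0$. Thus $X'_\gamma P_\lambda\subseteq B_\alpha+B_\beta$. By Lemma~\ref{lem:basic}(ii), this subspace of $B_\gamma$ has dimension at least $u-o(u)$. Therefore $\dim(B_\alpha+B_\beta+B_\gamma)\leqslant2u+o(u)$. Let $I_\alpha\colon H\to H^3$ be the block of $X'_\alpha$ from $H_\alpha$ to $H^3$. It lifts $\iota_\alpha$, and
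\begin{equation}\label{eq:line}
\rk\begin{pmatrix}I_\alpha&I_\beta&I_\gamma\end{pmatrix}\leqslant2u+o(u)\quad\text{for every line }(\alpha,\beta,\gamma).
\end{equation}

We now compute with tame sequences modulo $\equiv$. By Lemma~\ref{lem:basic}(i), a sequence with invertible class is invertible modulo $\equiv$. Multiply all the $I_\alpha$ on the left by the inverse of $(I_{o_1}\ I_{o_2}\ I_{o_3})$, so that $I_{o_i}\equiv e_i$. By \eqref{eq:line} for the lines of the first kind, the component of $I_{a_{ij}}$ outside the positions $i,j$ has rank $o(u)$. Multiplying $I_{a_{ij}}$ on the right by the inverse of its $i$-th component, we get $I_{a_{ij}}\equiv e_i-e_jZ^{ij}_a$, where $Z_a^{ij}$ lifts $\pi(a)$. For the lines of the second kind, \eqref{eq:line} now says that
\[Z^{23}_aZ^{12}_b\equiv Z^{13}_c\quad\text{for }(a,b,c)\in\mathcal R.\]
In particular, $Z^{23}_a\equiv Z^{13}_a(Z^{12}_1)^{-1}$, $Z^{12}_b\equiv(Z^{23}_1)^{-1}Z^{13}_b$ and $Z^{23}_1Z^{12}_1\equiv Z^{13}_1$. Hence the sequences $Z_a=(Z^{13}_1)^{-1}Z^{13}_a$ are the required lifts.
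\end{proof}

\section{A rigid sequence of representations}

This section does not use (L).

\subsection{The group}
Fix a prime $p>10^4$. Let $\Lambda=\mathbb F_p\langle t_1,\dots,t_4\rangle$ be the free algebra, and let $\Lambda_1$ be the span of $1,t_1,\dots,t_4$. Let $\Gamma\leqslant GL_3(\Lambda)$ be generated by the groups of elementary matrices
\[L_1=e_{23}(\Lambda_1),\qquad L_2=e_{31}(\Lambda_1),\qquad L_3=e_{12}(\Lambda_1).\]
Taking commutators shows that $\Gamma$ contains all elementary matrices. For $\{i,j,k\}=\{1,2,3\}$, put $K_i=\langle L_j,L_k\rangle$. This is a finite $p$-group of nilpotency class two. Put $K=K_1\cup K_2\cup K_3$. The next lemma is well known \cite{DJ,EJ}; we recall the proof.

\begin{lemma}\label{lem:angle}
In a finite-dimensional unitary representation, let $e_j$ be the projection onto the $L_j$-fixed vectors.
\begin{enumerate}[(i)]
\item In a representation of $K_i$ without non-zero fixed vectors, $\|e_je_k\|\leqslant p^{-1/2}<\frac1{100}$.
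\item In a representation of $\Gamma$, the operator $Q=\sum_j(1-e_j)$ satisfies $Q^2\geqslant\frac12Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume that the representation is irreducible. If it has dimension one, then $e_je_k=0$. Otherwise, commutators define a non-trivial scalar bicharacter on $L_j\times L_k$. Its kernel in $L_k$ has index at least $p$. An element of $L_k$ outside this kernel maps the $L_j$-fixed vectors to eigenvectors for a non-trivial character of $L_j$. Hence $\|e_je_ke_j\|\leqslant1/p$.

(ii) Put $q_j=1-e_j$. By (i), the non-zero eigenvalues of $q_j+q_k$ are at least $1-p^{-1/2}$. So $q_jq_k+q_kq_j\geqslant-p^{-1/2}(q_j+q_k)$. Summing over the three pairs gives $Q^2\geqslant(1-2p^{-1/2})Q$.
\end{proof}

Let $q=q_\nu$ be an increasing sequence of primes greater than $p$, and let $\zeta\in\overline{\mathbb F}_p$ have order $q$. The clock and shift matrices $\mathsf a,\mathsf b\in GL_q(\overline{\mathbb F}_p)$ satisfy $\mathsf{aba}^{-1}\mathsf b^{-1}=\zeta$. Sending $t_1,\dots,t_4$ to $\mathsf a,\mathsf a^{-1},\mathsf b,\mathsf b^{-1}$ maps $\Gamma$ onto a finite group $\Gamma_q$.

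By Whitehead's identity, $\operatorname{diag}(\mathsf a,\mathsf a^{-1},1)$ and $\operatorname{diag}(\mathsf b,1,\mathsf b^{-1})$ are the images of two elements of $\Gamma$ which do not depend on $q$. Their commutator is $\operatorname{diag}(\zeta,1,1)$. Permuting the coordinates and multiplying, we get a fixed product of commutators $z\in\Gamma$ whose image in every $\Gamma_q$ is the scalar $\zeta$.

Since $\zeta$ is central of order $q$, there is an irreducible unitary representation $\rho$ of $\Gamma$ on a finite-dimensional space $H$, factoring through $\Gamma_q$, with
\[\rho(z)=\lambda=e^{2\pi i/q}.\]
As $\det\rho(z)=1$, the dimension of $H$ is divisible by $q$. We take $u=\dim H$ as the scale.

Write $z$ as a word in $K$. Let $\Sigma\subseteq\Gamma$ consist of $K$ and the initial segments of this word. Let $\mathcal R$ consist of the triples $(a,b,ab)\in\Sigma^3$ and the triple $(z,1,1)$. Since $\lambda\to1$, the unitaries $\pi(a)=[\rho(a)]$ satisfy $\pi(a)\pi(b)=\pi(c)$ for all $(a,b,c)\in\mathcal R$.

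\begin{te}\label{thm:rigid}
There are no lifts $Z_a$ of $\pi(a)$, $a\in\Sigma$, with $Z_aZ_b\equiv Z_c$ for all $(a,b,c)\in\mathcal R$.
\end{te}

Given such lifts, we shall find an almost invariant inner product for $\rho\oplus Z$ in which the two summands are so nearly parallel that it distinguishes $\lambda$ from $1$.

\subsection{Positive forms}
A \emph{form} is a positive definite matrix, also viewed as a quadratic form. An invertible $t$ acts on forms by $t\cdot h=(t^{-1})^*ht^{-1}$. The forms make up a complete Riemannian manifold with distance $d(h,k)^2=\tr\log^2(h^{-1}k)$. A tangent vector at $h$ is $hX$, where $X$ is self-adjoint for $h$, and its squared length is $\tr X^2$. Restriction to a subspace and passage to the quotient form are $1$-Lipschitz. The ordered list of logarithms of the eigenvalues of $h^{-1}k$ is $1$-Lipschitz in each variable, for the Euclidean norm divided by $\sqrt u$. See \cite[Chapter 6]{Bh} for this geometry.

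Put
\begin{gather*}
G(h,k)=(h+k)^{-1}(h-k)=2(h+k)^{-1}h-1,\\
S(h,k)=\tr\log\tfrac{h+k}2-\tfrac12\tr\log h-\tfrac12\tr\log k.
\end{gather*}
The operator $G(h,k)=-G(k,h)$ is self-adjoint for $h$ and for $k$, with spectrum in $(-1,1)$. It satisfies $G(t\cdot h,t\cdot k)=tG(h,k)t^{-1}$. The function $S\geqslant0$ is the S-divergence of \cite{Sr}, and it is invariant under the diagonal action. Differentiating shows that its derivative in the direction $hX$ is $\frac12\tr(G(h,k)X)$. Because $G$ is bounded, errors of small rank have a small effect, however large their norm:
\begin{equation}\label{eq:lowrank}
\tr\big(G(h,k)-G(h,k')\big)^2\leqslant\tfrac4u\rk(k-k').
\end{equation}

For sequences of forms, write $h\sim k$ if $\tr G(h,k)^2=o(1)$. This means that all but $o(u)$ eigenvalues of $h^{-1}k$ are $1+o(1)$. By the min-max principle, it also means that $k=(1+o(1))h$ uniformly on a subspace of codimension $o(u)$. Hence $\sim$ is an equivalence relation. It is preserved by the diagonal action, by restriction and by inversion, and so also by passage to quotient forms. Moreover, $h\equiv k$ implies $h\sim k$.

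\begin{lemma}\label{lem:schur}
If $f$ is a sequence of forms on $H$ with $\rho(a)\cdot f\sim f$ for all $a\in K$, then $f\sim c1$ for a sequence of scalars $c>0$.
\end{lemma}

\begin{proof}
Rescale $f$ so that a median eigenvalue is $1$. If $f'\sim f$, then $f'\equiv f''$ for a form with $(1-o(1))f\leqslant f''\leqslant(1+o(1))f$. Hence $(1+f')^{-1}$ and $(1+f)^{-1}$ have the same class. So the class of $(1+f)^{-1}$ commutes with $\pi(K)$. Apply Lemma~\ref{lem:angle}(ii) to the conjugation action on $\End(H)$. By Schur's lemma, this class is a scalar. The normalization forces the scalar to be $\frac12$, so $f\sim1$.
\end{proof}

\begin{lemma}\label{lem:triangle}
Let $h_1,h_2,h_3$ be forms on a vector space $W$, and put $G_{ij}=G(h_i,h_j)$. Then
\[\sum_{i<j}\tr G_{ij}^2\leqslant50\,\Xi,\qquad\text{where }\ \Xi=\tr(G_{12}G_{13}+G_{21}G_{23}+G_{31}G_{32}).\]
\end{lemma}

\begin{proof}
We may assume that $h_1+h_2+h_3=1$. Put $m_k=1-h_k$, and give $W^3$ the inner product $m_1\oplus m_2\oplus m_3$. Let $L$ be the operator with blocks $L_{kk}=1$ and $L_{jk}=-m_j^{-1}h_i$, where $\{i,j,k\}=\{1,2,3\}$. It is self-adjoint and kills the diagonal copy of $W$. The orthogonal projection $\Pi$ onto the diagonal has blocks $\Pi_{jk}=m_k/2$.

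Put $\varrho=\dim W/u$. Since $m_j^{-1}h_i=\frac12(1+G_{ik})$ and $G_{ik}=-G_{ki}$, we have $\tr L=3\varrho$ and $\tr L^2=\frac92\varrho+\frac12\Xi$. Therefore the self-adjoint operator $X=L-\frac32(1-\Pi)$ has $\tr X^2=\frac12\Xi$. Its diagonal blocks are $\frac34(\frac13-h_k)$. Writing $\epsilon_k^2=\tr(h_k-\frac13)^2$ with $\epsilon_k\geqslant0$, we get
\[\Xi\geqslant\tfrac98(\epsilon_1^2+\epsilon_2^2+\epsilon_3^2).\]

The operator $G_{12}$ is similar to the Hermitian contraction $g=m_3^{-1/2}(h_1-h_2)m_3^{-1/2}$. With $\alpha=\sqrt{2/3}$, we have
\[\tfrac23g=h_1-h_2+\alpha(\alpha-m_3^{1/2})g+m_3^{1/2}g(\alpha-m_3^{1/2}),\qquad\tr(\alpha-m_3^{1/2})^2\leqslant\epsilon_3^2/\alpha^2.\]
Hence $\frac23(\tr g^2)^{1/2}\leqslant\epsilon_1+\epsilon_2+\frac94\epsilon_3$, and so $\tr G_{12}^2\leqslant16\sum_k\epsilon_k^2$. The same bound holds for the other two pairs, and $48\cdot\frac89<50$.
\end{proof}

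A form $h$ on $H\oplus H$ can be written uniquely as
\[h(v,w)=f(v)+g(w-Tv),\]
where $f,g$ are forms on $H$ and $T\in\End(H)$. We write $h=(f,g,T)$. Here $f$ is the quotient form modulo $0\oplus H$, and $f+T^*gT$ is the restriction to $H\oplus0$. Put $h^{(s)}=(f,e^sg,T)$. Then $d(h,h^{(s)})=|s|$.

\begin{lemma}\label{lem:push}
Let $h=(f,g,T)$ and $k=(f',g',T')$, and put $\Theta=(T-T')^*(g^{-1}+g'^{-1})^{-1}(T-T')$. Then
\[\frac{d}{ds}\Big|_{s=0}S(h^{(s)},k^{(s)})=\tr\big((f+f'+\Theta)^{-1}\Theta\big)\leqslant\tr G(h,k)^2.\]
\end{lemma}

\begin{proof}
The quotient form of $h^{(s)}+k^{(s)}$ is $f+f'+e^s\Theta$, and its restriction to $0\oplus H$ is $e^s(g+g')$. Factoring the determinants, we see that $S(h^{(s)},k^{(s)})$ equals $\tr\log(f+f'+e^s\Theta)$ plus a constant. This gives the equality.

The middle expression depends only on $h$, $k$ and the subspace $0\oplus H$. Take $\frac12(h+k)$ as the inner product, so that $h=1+G$ and $k=1-G$ with $G=G(h,k)$. Write $G=\left(\begin{smallmatrix}A&B^*\\B&D\end{smallmatrix}\right)$, where $D$ acts on $0\oplus H$ and $A$ on its orthogonal complement. Taking Schur complements gives $f+f'+\Theta=2$ and $\Theta=2B^*(1-D^2)^{-1}B$. Since $G^2\leqslant1$, we have $BB^*\leqslant1-D^2$. So the middle expression equals
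\[\tr BB^*+\tr\big(D^2(1-D^2)^{-1}BB^*\big)\leqslant\tr BB^*+\tr D^2\leqslant\tr G^2.\qedhere\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}
Suppose that such lifts exist. After changes of rank $o(u)$, we have $\|Z_a-\rho(a)\|=o(1)$. In particular, the $Z_a$ are invertible. The relations give $Z_1\equiv1$ and $Z_z\equiv1$, and we take $Z_1=1$. Put $\tau(a)=\rho(a)\oplus Z_a$. Then $\tau(a)\tau(b)\equiv\tau(ab)$ for $a,b\in K_i$. The product of the $\tau(a)$ along the word for $z$ is $\equiv\lambda\oplus1$.

Let $\hh=(h_1,h_2,h_3)$ be a triple of forms on $H\oplus H$. With $a_i\in K_i$ independent and uniformly distributed, define
\[\mathcal E(\hh)=\sum_{i<j}\E\,S\big(\tau(a_i)\cdot h_i,\tau(a_j)\cdot h_j\big),\qquad\Delta(\hh)=\sum_{i<j}\E\tr G\big(\tau(a_i)\cdot h_i,\tau(a_j)\cdot h_j\big)^2.\]

\medskip
\emph{Step 1: a gradient estimate.} We claim that there is a sequence $\epsilon=o(1)$, independent of $\hh$, such that
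\begin{equation}\label{eq:garland}
\Delta(\hh)\leqslant100\,\|\nabla\mathcal E(\hh)\|^2+\epsilon.
\end{equation}
Let $\{i,j,k\}=\{1,2,3\}$. For $a\in K_i$, put
\[\varphi_{ij}(a)=\E_{b\in K_j}\,G\big(h_i,\tau(a)^{-1}\tau(b)\cdot h_j\big).\]
This function takes values in the Euclidean space of $h_i$-self-adjoint operators, with inner product $\tr(XY)$. Let $\bar\varphi_{ij}$ be its mean. The $i$-th component of the gradient is $\nabla_i\mathcal E=\frac12(\bar\varphi_{ij}+\bar\varphi_{ik})$. So $\langle\bar\varphi_{ij},\bar\varphi_{ik}\rangle\leqslant\|\nabla_i\mathcal E\|^2$.

For $c\in L_k\subseteq K_i\cap K_j$ we have $\tau(ca)^{-1}\tau(cb)\equiv\tau(a)^{-1}\tau(b)$. By \eqref{eq:lowrank}, $\varphi_{ij}$ is left $L_k$-invariant up to an error $o(1)$ which is uniform in $\hh$. Likewise, $\varphi_{ik}$ is almost left $L_j$-invariant. Both functions are uniformly bounded. Lemma~\ref{lem:angle}(i), applied to the functions of mean zero on $K_i$, gives
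\[\E_a\tr\big(\varphi_{ij}(a)\varphi_{ik}(a)\big)\leqslant\|\nabla_i\mathcal E\|^2+\tfrac1{200}\big(\E_a\tr\varphi_{ij}(a)^2+\E_a\tr\varphi_{ik}(a)^2\big)+o(1).\]
Sum over $i$. By equivariance of $G$, the left side becomes the expectation of $\Xi$ for the three forms $\tau(a_i)\cdot h_i$. This is at least $\Delta/50$ by Lemma~\ref{lem:triangle}. By convexity, the right side is at most $\|\nabla\mathcal E\|^2+\Delta/100+o(1)$. This proves \eqref{eq:garland}.

\medskip
\emph{Step 2: a variational problem.} For $h=(f,g,T)$, let $\theta_1\leqslant\dots\leqslant\theta_u$ be the eigenvalues of $f^{-1}T^*gT$. Put
\[\Phi(h)=\frac1{\lceil u/2\rceil}\sum_{l\leqslant\lceil u/2\rceil}\log(1+\theta_l).\]
The numbers $1+\theta_l$ are the eigenvalues of a restriction of $h$ relative to a quotient of $h$. Hence $\Phi$ is Lipschitz with constant $2\sqrt2<3$.

Let $h^0(v,w)=\|v\|^2+9\|w-v\|^2$ and $\hh^0=(h^0,h^0,h^0)$. Then $\Phi(h^0)=\log10$. The form $h^0$ is invariant under $\rho\oplus\rho$, so $\mathcal E(\hh^0)=o(1)$. Choose a positive sequence $\kappa\to0$ with $\mathcal E(\hh^0)=o(\kappa)$ and $\epsilon=o(\kappa)$. Put
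\[\eta=|\lambda-1|,\qquad t=\log(1+4/\eta^2),\qquad F(\hh)=\mathcal E(\hh)-\kappa\min(\Phi(h_1),t).\]
Note that $t\to\infty$. For each $\nu$, the function $F$ is continuous and bounded below on a complete metric space. Ekeland's variational principle \cite{Ek} gives a triple $\hh$ with
\begin{equation}\label{eq:ekeland}
F(\hh)\leqslant F(\hh^0),\qquad F(\mathbf k)\geqslant F(\hh)-\kappa^2d(\hh,\mathbf k)\quad\text{for all }\mathbf k.
\end{equation}
Write $h=h_1=(f,g,T)$. The first inequality gives $\Phi(h)\geqslant\log10-o(1)$. The second gives $\|\nabla\mathcal E(\hh)\|\leqslant4\kappa$. By \eqref{eq:garland}, it follows that $\Delta(\hh)=o(\kappa)$.

The groups $K_i$ are finite and fixed. So $\tau(a)\cdot h_i\sim\tau(b)\cdot h_j$ for all $i\neq j$, $a\in K_i$ and $b\in K_j$. Taking $a=b=1$, and then only $b=1$, we obtain
\begin{equation}\label{eq:inv}
\tau(a)\cdot h\sim h\quad\text{for all }a\in K.
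\end{equation}

\medskip
\emph{Step 3: $\Phi(h)\geqslant t$.} By \eqref{eq:inv}, Lemma~\ref{lem:schur} applies to both $f$ and $f+T^*gT$. Hence all but $o(u)$ of the numbers $1+\theta_l$ agree up to a factor $1+o(1)$. Their median is at least $e^{\Phi(h)}\geqslant10-o(1)$. So all but $o(u)$ of the $\theta_l$ are at least $1$. Passing from $h$ to $h^{(s)}$ multiplies each $\theta_l$ by $e^s$. Therefore
\[\frac d{ds}\Big|_{s=0}\Phi(h^{(s)})\geqslant\tfrac12-o(1).\]
Suppose that $\Phi(h)<t$. By Lemma~\ref{lem:push},
\[\frac d{ds}\Big|_{s=0}F\big(h_1^{(s)},h_2^{(s)},h_3^{(s)}\big)\leqslant\Delta(\hh)-\kappa\big(\tfrac12-o(1)\big)\leqslant-\kappa/4.\]
This path has speed $\sqrt3$, so by \eqref{eq:ekeland} the derivative is at least $-\sqrt3\kappa^2$. This is a contradiction. Thus $\Phi(h)\geqslant t$, and at least half of the $\theta_l$ are at least $4/\eta^2$.

\medskip
\emph{Step 4: the element $z$.} Applying \eqref{eq:inv} along the word for $z$ shows that $h\sim k$, where $k=(\lambda\oplus1)\cdot h=(f,g,\bar\lambda T)$. For this pair, $\Theta=\frac12\eta^2T^*gT$. Lemma~\ref{lem:push} gives
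\[\tr G(h,k)^2\geqslant\frac1u\sum_{l=1}^u\frac{\eta^2\theta_l}{4+\eta^2\theta_l}\geqslant\frac14.\]
This contradicts $h\sim k$. \qed

\section{The commutator}

\begin{te}\label{thm:final}
There is a commuting finite tuple in a tracial ultraproduct of matrix algebras which has no commuting lift.
\end{te}

\begin{proof}
Otherwise (L) holds. Theorem~\ref{thm:rank}, applied to $\Sigma$, $\mathcal R$ and $\pi$ from the previous section, then gives lifts which Theorem~\ref{thm:rigid} excludes.
\end{proof}

\begin{cor}
The Main Theorem holds. It also holds for the normalized Schatten $s$-norm, for every $1\leqslant s<\infty$, with $k_0$ independent of $s$.
\end{cor}

\begin{proof}
Apply the proof of Lemma~\ref{lem:L} to the tuple of Theorem~\ref{thm:final}.
\end{proof}

\end{document}
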